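\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title{Monotonicity in half-spaces without the condition $f(0)\ge 0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Berestycki, Caffarelli and Nirenberg proved that positive solutions of $-\Delta u=f(u)$ in a half-space, with zero boundary values, increase in the normal direction if $f$ is Lipschitz and $f(0)\ge0$. For $f(0)<0$ the problem has remained open in dimensions $N\ge3$. We settle it in every dimension: a nonnegative solution is either positive and strictly increasing, or it is the one-dimensional periodic solution. No growth condition is needed if $f$ is globally Lipschitz. If $f$ is locally Lipschitz, boundedness on strips suffices. We also prove the symmetry of nonnegative solutions in slabs in every dimension, and the one-dimensional symmetry of bounded solutions in $\R^3_+$. The proof uses a nonlinear version of the resonant Fourier coefficient of Farina and Soave.
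\end{abstract}

\section{Introduction}

Let $N=n+1\ge2$. We write points as $(x,t)\in\R^n\times\R$ and put $\Sigma_H=\R^n\times(0,H)$ for $0<H\le\infty$, so that $\Sigma_\infty=\R^N_+$. We study solutions $u\in C^2(\Sigma_H)\cap C(\R^n\times[0,H))$ of
\begin{equation}\label{P}
-\Delta u=f(u),\quad u\ge0\quad\text{in }\Sigma_H,\qquad u(\cdot,0)=0 .
\end{equation}
We assume one of the two usual hypotheses:
\begin{itemize}
\item[(A1)] $f$ is globally Lipschitz on $[0,\infty)$;
\item[(A2)] $f$ is locally Lipschitz on $[0,\infty)$ and $u$ is bounded in $\Sigma_h$ for every $h<H$.
\end{itemize}

\subsection*{Previous results}

If $f(0)\ge0$, every positive solution in $\R^N_+$ satisfies $u_t>0$. After work of Dancer \cite{D92} on bounded solutions, this was proved by Berestycki, Caffarelli and Nirenberg \cite{BCN96,BCN97} under (A1). For (A2) see Farina \cite{F20}.

If $f(0)<0$, there can be non-monotone solutions. Extend $f$ by $f(0)$ to the negative axis, and let $U$ be the maximal solution of
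\[
U''+f(U)=0,\qquad U(0)=U'(0)=0 .
\]
It is even and $U''(0)>0$. If $U'$ has a positive zero, we call the first one $L$. Then $U$ is nonnegative and $2L$-periodic, it vanishes exactly on $2L\mathbb Z$, and $U(t)$ solves \eqref{P}. The model case is $f(s)=s-1$, $U=1-\cos t$. The best results for $f(0)<0$ were the following.

\begin{itemize}
\item For $N=2$, positive solutions are monotone under (A1) \cite{BCN97}. Farina and Sciunzi \cite{FS16,FS17} proved that for $N=2$ and locally Lipschitz $f$, every nonnegative solution is monotone or equal to the periodic solution $U$. They also proved symmetry in planar strips. This answered, for $N=2$, a question raised in \cite[p.~486]{BCN96}.
\item For $f(s)=s-1$, Farina and Soave \cite{FSo} proved that $1-\cos t$ is the only solution bounded on strips when $N\le3$. Cort\'azar, Elgueta and Garc\'ia-Meli\'an \cite{CEG} proved that it is the only solution for every $N$.
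\item For globally Lipschitz $f\in C^1$ and any $N$, the alternative ``monotone or equal to $U$'' is proved in \cite{CEG} under the additional hypothesis $u\ge U$. Partial results for bounded solutions are in Dancer \cite{D09}.
\end{itemize}

For general $f$ with $f(0)<0$ and $N\ge3$, monotonicity was not known even for bounded positive solutions. See the discussion of this problem in \cite{BDGQ}, and the recent overview in \cite{BF}.

\subsection*{New results}

\begin{theorem}[Half-spaces]\label{half}
Let $N\ge2$ and $f(0)<0$. Let $u$ solve \eqref{P} in $\R^N_+$, and assume {\rm(A1)} or {\rm(A2)}. Then either $u>0$ and $u_t>0$ in $\R^N_+$, or $U$ is periodic and $u(x,t)\equiv U(t)$.
\end{theorem}

Together with \cite{BCN97,F20}, this shows that under (A1) or (A2) \emph{every positive solution in a half-space is strictly monotone, whatever the sign of $f(0)$}.

Theorem \ref{half} is the case $H=\infty$ of the next result, in which nothing is prescribed at $t=H$.

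\begin{theorem}\label{main}
Let $N\ge2$, $0<H\le\infty$ and $f(0)<0$. Let $u$ solve \eqref{P}, and assume {\rm(A1)} or {\rm(A2)}. Then exactly one of the following holds.
\begin{itemize}
\item[\rm(a)] $u>0$ in $\Sigma_H$, $u_t>0$ in $\Sigma_{H/2}$, and $u(x,t)<u(x,2\lambda-t)$ whenever $0<t<\lambda<H/2$.
\item[\rm(b)] $U$ is periodic, $2L<H$, and $u(x,t)\equiv U(t)$.
\end{itemize}
\end{theorem}

It also answers the symmetry question for slabs in every dimension.

\begin{corollary}[Slabs]\label{slab}
Let $N\ge2$, $H<\infty$ and $f(0)<0$. Let $u\in C^2(\Sigma_H)\cap C(\overline{\Sigma_H})$ solve \eqref{P} with $u(\cdot,H)=0$. Assume that $f$ is globally Lipschitz, or that $f$ is locally Lipschitz and $u$ is bounded. Then $u(x,t)\equiv u(x,H-t)$. Moreover, either $u>0$ in $\Sigma_H$ and $u_t>0$ in $\Sigma_{H/2}$, or $u\equiv U$ and $H=2jL$ for an integer $j\ge2$.
\end{corollary}

Bounded positive solutions in $\R^3_+$ were known to be one-dimensional when $f(0)\ge0$; see \cite{BCN97} for $f\in C^1$, and also \cite{FV}. We obtain the remaining case.

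\begin{corollary}\label{three}
Let $f$ be locally Lipschitz with $f(0)<0$. Every bounded solution of \eqref{P} in $\R^3_+$ depends only on $t$.
\end{corollary}

Finally, the uniqueness theorem for $f(s)=s-1$ extends to increasing nonlinearities in every dimension.

\begin{corollary}\label{incr}
In Theorem \ref{half}, assume also that $\operatorname{ess\,inf}_{(s,\infty)}f'>0$ for every $s>0$. Then $u\equiv U$ and $U$ is periodic. In particular, for $f(s)=s^p-1$ with $p>1$ and any $N\ge2$, $U$ is the only solution of \eqref{P} in $\R^N_+$ that is bounded on strips.
\end{corollary}

We make no claim when both (A1) and (A2) fail.

\subsection*{The method}

For $f(s)=s-1$, the key observation of Farina and Soave \cite{FSo} is that the resonant Fourier coefficient $\int_0^{2\pi}u(x,t)\sin t\,dt$ is subharmonic in $x$, because the boundary term has a sign. They then apply Liouville's theorem, which requires $n\le2$.

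Up to sign, their coefficient equals
\[
\int_0^L w(x,t)\,U'(t)\,dt,\qquad w(x,t)=u(x,2L-t)-u(x,t).
\]
This expression makes sense for any $f$ for which $U$ is periodic. We use it as follows.

The moving plane can stop only at height $L$, and only if horizontal translates of $u$ converge to $U$. This reduction relies on unique continuation, as in \cite{FS16}; compare also \cite{CEG,D09}. At that height $w\ge0$, and a slight modification of the coefficient is almost superharmonic wherever it is small. We do not show that it is constant. We show only that it cannot decay exponentially, and this holds in every dimension.

This lower bound allows us to rescale $u-U$ to a nonzero solution of the linearized equation whose exponential growth rate is as small as we wish. The rescaling points are chosen by a weighted maximization, in the spirit of the doubling lemma of \cite{PQS}. The limit inherits two sign conditions from $u$, and a linear Liouville theorem (Proposition \ref{liou}) shows that they are incompatible.

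\section{Preliminaries}

Throughout, $f(0)<0$. We let $g$ be the Borel function equal to $f'$ where $f$ is differentiable and to $0$ elsewhere.

We use the following standard facts about $\Delta z+cz=0$ with $c$ bounded: Harnack's inequality, the strong maximum principle and Hopf's lemma for nonnegative solutions, and local $W^{2,r}$ estimates up to a flat boundary on which $z=0$ \cite{GT}. By the $W^{2,r}$ and Schauder estimates, solutions of \eqref{P} are $C^2$ up to $t=0$, and locally bounded families of solutions are precompact in $C^2_{\loc}(\R^n\times[0,H))$.

We also use unique continuation \cite[\S17.2]{H}: if $c$ is locally bounded, a $W^{2,2}_{\loc}$ solution in a connected open set that vanishes on a nonempty open subset vanishes identically. Extending by zero, one sees that the same conclusion holds in a slab if $z=z_t=0$ on a horizontal hyperplane. The hyperplane may be interior, or a boundary hyperplane up to which $z$ is $W^{2,2}_{\loc}$.

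\emph{It suffices to prove Theorem \ref{main} under {\rm(A1)}.} Indeed, assume (A2), let $h<H$, and replace $f$ by $f(\min\{\cdot,M\})$ with $M>\sup_{\Sigma_h}u$. Apply the theorem in $\Sigma_h$. If (a) holds for every $h<H$, it holds for $H$. If (b) holds for some $h$, the periodic profile stays below $M$, so it is the profile $U$ of the original $f$. Then $u\equiv U$ in $\Sigma_H$ by unique continuation.

Until the end of Section \ref{secmp}, $f$ has global Lipschitz constant $K$ and $u$ is a fixed solution of \eqref{P}. The next two lemmas are of a known type (compare \cite{BCN96,BCN97}). We include short proofs.

\begin{lemma}\label{growth}
Let $0<s\le h<H$. There are $C,\gamma>0$ such that
\[
u(x,t)+|\nabla u(x,t)|\le Ce^{\gamma|x-y|}\bigl(1+u(y,s)\bigr)\qquad(x,y\in\R^n,\ 0\le t\le h).
\]
\end{lemma}

\begin{proof}
Fix $h<h_1<h_2<H$ and put $z=u+\frac12|f(0)|\,t(h_2-t)$ in $\Sigma_{h_2}$. Then $0\le u<z$ and $\Delta z=f(0)-f(u)$. Hence $\Delta z+cz=0$ with $|c|\le K$.

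For $\xi\in\R^3$ with $|\xi|<h_2$, put
\[
\zeta(x,\xi)=\frac{z(x,|\xi|)}{|\xi|}=\int_0^1z_t(x,\theta|\xi|)\,d\theta .
\]
This function of $n+3$ variables is nonnegative and locally Lipschitz. It solves $\Delta\zeta+c(x,|\xi|)\zeta=0$ off the set $\{\xi=0\}$. That set has codimension three, so $\zeta$ is a weak solution across it.

Harnack's inequality along a chain of at most $C(1+|x-y|)$ balls of fixed radius gives
\[
z(x,t)/t\le Ce^{\gamma|x-y|}z(y,s)/s\qquad(0<t\le h_1).
\]
This proves the bound for $u$ up to height $h_1$. The gradient bound follows from $|\Delta u|\le Ku+|f(0)|$ and local estimates.
\end{proof}

\begin{lemma}\label{narrow}
For every $\gamma>0$ there is $d=d(n,K,\gamma)>0$ with the following property. Let $S=\R^n\times(t_1,t_2)$ with $t_2-t_1\le d$. If $z\in C^2(S)\cap C(\overline S)$ satisfies $|\Delta z|\le K|z|$ and $|z|\le Ce^{\gamma|x|}$ in $S$, and $z\ge0$ on $\partial S$, then $z\ge0$ in $S$.
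\end{lemma}

\begin{proof}
Put $\mu=\sqrt n(\gamma+1)$, $\nu=(\mu^2+K+1)^{1/2}$, $d=\pi/(2\nu)$, and
\[
\Phi=\cos\Bigl(\nu\bigl(t-\tfrac{t_1+t_2}2\bigr)\Bigr)\sum_{i=1}^n\cosh(\mu x_i).
\]
Then $\Phi>0$ on $\overline S$, $\Delta\Phi=-(K+1)\Phi$, and $z/\Phi\to0$ as $|x|\to\infty$. If $z$ is negative somewhere, $z/\Phi$ has a negative minimum $-\beta$ at an interior point. There $z+\beta\Phi$ has a zero minimum, so
$0\le\Delta(z+\beta\Phi)\le K\beta\Phi-(K+1)\beta\Phi<0$, a contradiction.
\end{proof}

\section{A Liouville theorem for the linearized equation}

In this section $U$ is periodic. Since $U$ is not constant, $U'$ and $U''$ have no common zero, by ODE uniqueness. Thus
\[
U'>0\text{ on }(0,L),\qquad U'(0)=U'(L)=0,\qquad U''(L)<0<U''(0).
\]
The zeros of $U'$ are isolated, so $f$ is differentiable at $U(t)$ for almost every $t$. Put $q(t)=g(U(t))$. Then $|q|\le K$, $U'\in W^{2,\infty}(\R)$, and
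\begin{equation}\label{lin}
(U')''+qU'=0\quad\text{a.e.}
\end{equation}

\begin{proposition}\label{liou}
There is $\eps_0=\eps_0(n,f)>0$ with the following property. Let $h>L$, and let $V$ belong to $W^{2,r}_{\loc}(\R^n\times[0,h))$ for all $r<\infty$. Suppose that
\[
\Delta V+q(t)V=0,\qquad |V|\le Ce^{\eps_0|x|}\qquad\text{in }\Sigma_h,
\]
and that
\[
V(\cdot,0)=0,\qquad V_t(\cdot,0)\ge0,\qquad V_t(\cdot,L)\ge0 .
\]
Then $V\equiv0$.
\end{proposition}

The smallness of $\eps_0$ is essential. For $f(s)=s-1$ we have $q=1$ and $L=\pi$, and $V=\cosh(\sqrt3x_1)\sin2t$ satisfies all the other hypotheses.

\begin{proof}
We construct an exponentially decaying solution $Z$ of the same equation in $\Sigma_L$ with $Z(\cdot,L)>0$, $Z_t(\cdot,L)=0$ and $Z(\cdot,0)<0$. We then apply Green's identity.

\emph{Functions of $t$.} Define $Z_j\in W^{2,\infty}(0,L)$ by
\begin{align*}
Z_0''+qZ_0&=0,& Z_0(L)&=1,\quad Z_0'(L)=0,\\
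Z_j''+qZ_j&=-Z_{j-1},& Z_j(L)&=Z_j'(L)=0\qquad(j\ge1).
\end{align*}
By \eqref{lin}, the Wronskian $Z_0U''-Z_0'U'$ is constant. Hence
\begin{equation}\label{sign}
Z_0(0)=U''(L)/U''(0)<0 .
\end{equation}
Let $G(\cdot,s)$ solve the homogeneous equation with $G(s,s)=0$ and $G_t(s,s)=-1$. Choose $M\ge1$ with $|Z_0|\le M$ and $|G_t|\le M$, so that $|G(t,s)|\le M(s-t)$ for $0\le t\le s\le L$. Since $Z_j(t)=-\int_t^LG(t,s)Z_{j-1}(s)\,ds$, induction gives
\begin{equation}\label{Zj}
|Z_j(t)|\le M^{j+1}\frac{(L-t)^{2j}}{(2j)!},\qquad
|Z_j'|+|Z_j''|\le C(j+1)^2\frac{(ML^2)^j}{(2j)!}.
\end{equation}

\emph{A function of $x$.} For $0<\rho\le1$ put $\eta(x)=\prod_{i=1}^n\operatorname{sech}(\rho x_i)$. Then $0<\eta\le2^ne^{-\rho|x|}$. For $a\in\R$ and $z\in\mathbb C$ with $|z|\le1$,
\[
|\cosh(a+z)|\ge\cosh(a+\operatorname{Re}z)\cos(\operatorname{Im}z)\ge e^{-1}(\cos1)\cosh a\ge\tfrac16\cosh a .
\]
Cauchy's estimates give $|\operatorname{sech}^{(k)}(a)|\le6\,k!\operatorname{sech}a$. Since $\Delta^j$ is a sum of $n^j$ derivatives of order $2j$, for every multi-index $\alpha$ we get
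\begin{equation}\label{eta}
|\partial^\alpha\Delta^j\eta|\le6^n(2j+|\alpha|)!\,(n\rho^2)^j\,\eta .
\end{equation}

\emph{The test function.} Put
\[
Z(x,t)=\sum_{j\ge0}Z_j(t)\,\Delta^j\eta(x),\qquad \vartheta=nML^2\rho^2 .
\]
Suppose $\vartheta\le1/2$. By \eqref{Zj} and \eqref{eta}, the series converges in $W^{2,\infty}(\Sigma_L)$, and
\[
|Z|+|\nabla Z|\le C\eta,\qquad |Z(x,0)-Z_0(0)\eta(x)|\le2\cdot6^nM\vartheta\,\eta(x).
\]
Termwise differentiation gives $\Delta Z+qZ=0$, $Z(\cdot,L)=\eta$ and $Z_t(\cdot,L)=0$. By \eqref{sign}, we can fix $\rho$ so small that $\vartheta\le1/2$ and $Z(\cdot,0)<0$ everywhere. Set $\eps_0=\rho/2$.

\emph{Conclusion.} Local estimates give $|\nabla V|\le Ce^{\eps_0|x|}$ in $\Sigma_L$. Integrate $Z\Delta V-V\Delta Z=0$ over $\{|x|<R\}\times(0,L)$ and let $R\to\infty$. The lateral terms tend to zero, and we obtain
\[
\int_{\R^n}\eta(x)V_t(x,L)\,dx+\int_{\R^n}\bigl(-Z(x,0)\bigr)V_t(x,0)\,dx=0 .
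\]
Both integrands are nonnegative, so $V_t(\cdot,0)\equiv0$. Unique continuation gives $V\equiv0$.
\end{proof}

\section{Rigidity at the stopping position}

For $0<\lambda<H/2$ put
\[
w_\lambda(x,t)=u(x,2\lambda-t)-u(x,t)\qquad\text{on }\overline{\Sigma_\lambda}.
\]
Then $|\Delta w_\lambda|\le K|w_\lambda|$, $w_\lambda(\cdot,\lambda)=0$, and $w_\lambda(\cdot,0)=u(\cdot,2\lambda)\ge0$.

In this section we fix $\Lambda\in(0,H/2)$ and assume that
\begin{equation}\label{MP}
w_\lambda\ge0\ \text{ in }\Sigma_\lambda\quad\text{for all }0<\lambda\le\Lambda .
\end{equation}
In particular $u_t\ge0$ for $0\le t\le\Lambda$. Put
\[
w=w_\Lambda,\qquad \omega(x)=w(x,\Lambda/2),\qquad m(x)=1+u(x,2\Lambda).
\]
By Harnack's inequality, for $0<\tau<\Lambda/2$ and $R>0$ there is a constant $C_{\tau,R}$ such that
\begin{equation}\label{Har}
C_{\tau,R}^{-1}\,\omega(y)\le w(x,t)\le C_{\tau,R}\,\omega(y)
\qquad(|x-y|\le R,\ \tau\le t\le\Lambda-\tau).
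\end{equation}

\begin{lemma}\label{limit}
Assume \eqref{MP}, and let $\omega(x_k)/m(x_k)\to0$. Then $U$ is periodic, $L=\Lambda$, $\omega(x_k)\to0$, and $u(x_k+\cdot,\cdot)\to U$ in $C^2_{\loc}(\R^n\times[0,H))$.
\end{lemma}

\begin{proof}
By \eqref{Har} and Lemma \ref{growth} with $s=h=2\Lambda$,
\[
u(x_k,2\Lambda)=w(x_k,0)\le w(x_k,\tau)+C\tau\,m(x_k)\le C_{\tau,1}\,\omega(x_k)+C\tau\,m(x_k),
\]
where $C$ does not depend on $\tau$. Divide by $m(x_k)$, let $k\to\infty$, and then let $\tau\to0$. This gives $u(x_k,2\Lambda)/m(x_k)\to0$. Hence $m(x_k)\to1$ and $\omega(x_k)\to0$.

By Lemma \ref{growth}, the translates $u(x_k+\cdot,\cdot)$ are locally bounded. Let $u_\infty$ be any subsequential limit. It solves \eqref{P}. By \eqref{Har}, $u_\infty(x,t)=u_\infty(x,2\Lambda-t)$ for $0\le t\le2\Lambda$. Thus $u_\infty$ vanishes on the interior hyperplane $t=2\Lambda$. So does its gradient, because $u_\infty\ge0$. Unique continuation, applied to the difference of two solutions, gives $u_\infty(x,t)=U(t-2\Lambda)$.

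The symmetry of $u_\infty$ now reads $U(t-2\Lambda)=U(-t)=U(t)$ on $[0,2\Lambda]$. By ODE uniqueness, $U$ is $2\Lambda$-periodic and $u_\infty=U$. Moreover $U'(\Lambda)=0$, and $U'\ge0$ on $(0,\Lambda)$. A zero of $U'$ in $(0,\Lambda)$ would also be a zero of $U''$, which is impossible. So $L=\Lambda$. Since every subsequential limit is $U$, the whole sequence converges.
\end{proof}

The next proposition is the main step.

\begin{proposition}\label{key}
Assume \eqref{MP}. Then either alternative {\rm(b)} of Theorem \ref{main} holds, or $\inf_{\R^n}\omega/m>0$.
\end{proposition}

\begin{proof}
Suppose that $\inf\omega/m=0$ and that (b) fails. By Lemma \ref{limit}, $U$ is periodic, $L=\Lambda$, and $\inf\omega=0$. Since $m\ge1$, the lemma also shows that for every sequence $(x_k)$,
\begin{equation}\label{star}
\omega(x_k)\to0\quad\Longrightarrow\quad u(x_k+\cdot,\cdot)\to U\ \text{ in }C^2_{\loc}(\R^n\times[0,H)).
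\end{equation}
If $\omega$ had a zero, \eqref{star} for a constant sequence would give (b). So $\omega>0$, and $w>0$ in $\Sigma_L$.

\medskip
\noindent\textbf{Step 1. The resonant coefficient is almost superharmonic where it is small.}
Fix $\eps>0$. By \eqref{lin}, the function $U'\in H^1_0(0,L)$ satisfies $\int_0^L\bigl((U'')^2-q(U')^2\bigr)=0$. Approximating it by compactly supported functions, we find an interval $I=(a,L-a)$, with $0<a<L/2$, on which the first Dirichlet eigenvalue $\sigma$ of $-d^2/dt^2-q$ satisfies $\sigma\le\eps^2/4$. Let $\psi\in W^{2,\infty}(I)$ be the positive eigenfunction with $\int_I\psi=1$. Define
\[
b(x)=\int_Iw(x,t)\psi(t)\,dt .
\]
Then $b\in C^2(\R^n)$. By \eqref{Har}, the quantities $b(x)$, $\omega(x)$ and $w(x,t)$ for $t\in I$ are comparable, with constants independent of $x$.

We have $\Delta w+cw=0$ in $\Sigma_L$, where
\[
c(x,t)=\frac{f(u(x,2L-t))-f(u(x,t))}{w(x,t)}
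=\int_0^1g\bigl((1-\theta)u(x,t)+\theta u(x,2L-t)\bigr)\,d\theta .
\]
Two integrations by parts in $t$ give
\[
\Delta b=\sigma b+\int_I(q-c)\,w\psi\,dt+w(x,L-a)\psi'(L-a)-w(x,a)\psi'(a).
\]
Since $\psi'(L-a)\le0\le\psi'(a)$, the boundary terms are nonpositive. Therefore
\begin{equation}\label{bineq}
\Delta b(x)\le\Bigl(\frac{\eps^2}4+C_\eps\|q-c(x,\cdot)\|_{L^1(I)}\Bigr)b(x).
\end{equation}

We claim that $\|q-c(x_k,\cdot)\|_{L^1(I)}\to0$ whenever $b(x_k)\to0$. By \eqref{star}, the functions
\[
\zeta_{k,\theta}(t)=(1-\theta)u(x_k,t)+\theta u(x_k,2L-t)
\]
converge to $U$ in $C^1(\overline I)$, uniformly in $\theta\in[0,1]$. So for large $k$, both $U$ and $\zeta_{k,\theta}$ have derivative at least some fixed $\kappa>0$ on $\overline I$, and take values in a fixed compact interval $J$. For any $\tilde g\in C(J)$, a change of variables gives
\[
\int_I|g(\zeta_{k,\theta})-g(U)|\,dt\le\frac2\kappa\|g-\tilde g\|_{L^1(J)}+\int_I|\tilde g(\zeta_{k,\theta})-\tilde g(U)|\,dt .
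\]
The last integral tends to $0$ uniformly in $\theta$, and $C(J)$ is dense in $L^1(J)$. Integrating in $\theta$ proves the claim.

By the claim and \eqref{bineq}, there is $\delta=\delta(\eps)>0$ such that
\begin{equation}\label{super}
\Delta b\le\tfrac12\eps^2\,b\qquad\text{on }\{b<\delta\}.
\end{equation}

\medskip
\noindent\textbf{Step 2. There is no exponential decay.}
We show that for every $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{slow}
\min\{1,\omega(y)\}\le C_\eps e^{\eps|x-y|}\,\omega(x)\qquad\text{for all }x,y\in\R^n .
\end{equation}
Take $b$ and $\delta$ from Step 1, fix $y$, and put
\[
R=\frac{2n}\eps,\qquad A=\min\Bigl\{\delta,\ \min_{|x-y|\le R}b(x)\Bigr\},\qquad \Phi(x)=Ae^{-\eps|x-y|}.
\]
By \eqref{Har}, $A\ge c_\eps\min\{1,\omega(y)\}$ with $c_\eps>0$ independent of $y$. For $|x-y|\ge R$,
\[
\Delta\Phi=\Bigl(\eps^2-\frac{(n-1)\eps}{|x-y|}\Bigr)\Phi\ge\tfrac12\eps^2\Phi .
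\]
The function $b-\Phi$ is nonnegative for $|x-y|\le R$, and its lower limit at infinity is nonnegative. If it were negative somewhere, it would have a negative minimum at a point with $|x-y|>R$. At that point $b<\Phi\le\delta$, so \eqref{super} would give
\[
0\le\Delta(b-\Phi)\le\tfrac12\eps^2(b-\Phi)<0 .
\]
Hence $b\ge\Phi$ everywhere. Since $b$ and $\omega$ are comparable, \eqref{slow} follows.

\medskip
\noindent\textbf{Step 3. Choice of the rescaling points.}
Let $\eps_0$ be given by Proposition \ref{liou}. Put
\[
v=u-U,\qquad D(x)=\min\Bigl\{1,\ \max_{0\le t\le3L/2}|v(x,t)|\Bigr\}.
\]
Since $U$ is symmetric about $L$, we have $\omega(x)=v(x,3L/2)-v(x,L/2)$. Thus $D\ge\min\{1,\omega/2\}>0$.

Choose $x_k$ with $1\ge\omega(x_k)\to0$. The function $y\mapsto D(y)e^{-\eps_0|y-x_k|}$ is positive and continuous, and tends to $0$ at infinity. Let $y_k$ be a maximum point, and put $\delta_k=D(y_k)>0$. Maximality and the triangle inequality give
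\begin{equation}\label{doub}
D(y_k+x)\le\delta_ke^{\eps_0|x|}\qquad(x\in\R^n).
\end{equation}
Comparing with $y=x_k$ and using $\delta_k\le1$, we also get
\[
e^{-\eps_0|y_k-x_k|}\ge D(x_k)\ge\omega(x_k)/2 .
\]
Now apply \eqref{slow} with $\eps=\eps_0/2$:
\[
\min\{1,\omega(y_k)\}\le Ce^{\eps_0|y_k-x_k|/2}\,\omega(x_k)\le C\sqrt{2\,\omega(x_k)}\longrightarrow0 .
\]
By \eqref{star}, it follows that $\delta_k\to0$.

\medskip
\noindent\textbf{Step 4. Linearization.}
Put $V_k(x,t)=v(y_k+x,t)/\delta_k$. Fix $R>0$ and take $k$ so large that $\delta_ke^{\eps_0R}<1$. By \eqref{doub}, the truncation in the definition of $D(y_k+x)$ is inactive for $|x|\le R$. Hence
\[
|V_k(x,t)|\le e^{\eps_0|x|}\quad(|x|\le R,\ 0\le t\le3L/2),\qquad
\max_{0\le t\le3L/2}|V_k(0,t)|=1 .
\]
In particular $\omega(y_k+x)\le2\delta_ke^{\eps_0|x|}$ for $|x|\le R$.

For $3L/2\le t\le7L/4$ we have $v(x,t)=v(x,2L-t)+w(x,2L-t)$, and $0\le w(x,2L-t)\le C\omega(x)$ by \eqref{Har}. Therefore
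\[
|V_k(x,t)|\le Ce^{\eps_0|x|}\qquad(|x|\le R,\ 0\le t\le7L/4),
\]
with $C$ independent of $R$ and $k$.

We also have $|\Delta V_k|\le K|V_k|$ and $V_k(\cdot,0)=0$. So a subsequence converges on $\R^n\times[0,7L/4)$, in $C^1_{\loc}$ and weakly in every $W^{2,r}_{\loc}$, to a function $V$. It satisfies
\[
|V|\le Ce^{\eps_0|x|},\qquad V(\cdot,0)=0,\qquad \max_{0\le t\le3L/2}|V(0,t)|=1 .
\]
For almost every $t$, $f$ is differentiable at $U(t)$, and for such $t$
\[
-\Delta V_k=\frac{f(U+\delta_kV_k)-f(U)}{\delta_k}\longrightarrow q(t)V .
\]
By dominated convergence, $\Delta V+qV=0$ in $\Sigma_{7L/4}$.

Finally, $u_t\ge0$ at $t=0$ and at $t=L$, while $U'(0)=U'(L)=0$. Hence $V_t(\cdot,0)\ge0$ and $V_t(\cdot,L)\ge0$. Proposition \ref{liou} gives $V\equiv0$, which contradicts the normalization.
\end{proof}

\section{Proof of Theorems \ref{half} and \ref{main}}\label{secmp}

The alternatives (a) and (b) exclude each other, because $U(2L)=0$. Assume that (b) fails.

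By Lemmas \ref{growth} and \ref{narrow}, $w_\lambda\ge0$ in $\Sigma_\lambda$ for all small $\lambda>0$. Put
\[
\Lambda=\sup\{\lambda\in(0,H/2):\ w_\mu\ge0\text{ in }\Sigma_\mu\text{ for all }0<\mu\le\lambda\}.
\]
Suppose that $\Lambda<H/2$. Then \eqref{MP} holds by continuity, and Proposition \ref{key} gives $\omega\ge c_0m$ for some $c_0>0$.

Fix $h\in(2\Lambda,H)$. Let $\gamma$ be given by Lemma \ref{growth} with $s=2\Lambda$, let $d$ be given by Lemma \ref{narrow}, and put $\tau=\frac13\min\{d,\Lambda\}$. By \eqref{Har}, there is $c_1>0$ with
\[
w_\Lambda(x,t)\ge c_1m(x)\qquad(\tau\le t\le\Lambda-\tau).
\]
For $\Lambda<\lambda\le h/2$, the gradient bound of Lemma \ref{growth} with $y=x$ gives
\[
|w_\lambda(x,t)-w_\Lambda(x,t)|\le C(\lambda-\Lambda)\,m(x)\qquad(0\le t\le\Lambda).
\]
So $w_\lambda\ge0$ on $\R^n\times[\tau,\Lambda-\tau]$ whenever $\lambda-\Lambda\in(0,\tau)$ is small enough. Apply Lemma \ref{narrow} in $\R^n\times(0,\tau)$ and in $\R^n\times(\Lambda-\tau,\lambda)$. We get $w_\lambda\ge0$ in $\Sigma_\lambda$ for all such $\lambda$, which contradicts the definition of $\Lambda$. Hence $\Lambda=H/2$.

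Now let $0<\lambda<H/2$. Proposition \ref{key}, applied at height $\lambda$, shows that $w_\lambda\not\equiv0$. Thus $w_\lambda>0$ in $\Sigma_\lambda$, and Hopf's lemma gives
\[
2u_t(x,\lambda)=-\partial_tw_\lambda(x,\lambda)>0 .
\]
If $u(x,2\lambda)=0$ for some $x$, then $u_t(x,2\lambda)=0$ and $w_\lambda(x,0)=0$. Hopf's lemma would then give $0<\partial_tw_\lambda(x,0)=-u_t(x,0)\le0$. So $u>0$ in $\Sigma_H$, and (a) holds.

This proves Theorem \ref{main}. Theorem \ref{half} is the case $H=\infty$. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{slab}]
Apply Theorem \ref{main} to $u(x,t)$ and to $u(x,H-t)$. If (b) holds for one of them, then $U(H)=0$. So $H=2jL$ with $j\ge2$, and both functions equal $U$. Otherwise (a) holds for both. Letting $\lambda\uparrow H/2$ gives $u(x,t)\le u(x,H-t)$ and $u(x,H-t)\le u(x,t)$ for $0<t<H/2$.
\end{proof}

The other two corollaries use the stability of monotone solutions. Suppose that $u_t>0$ in $\R^N_+$. Then preimages of null sets under $u$ are null, so $\nabla(f(u))=g(u)\nabla u$ almost everywhere. Each first derivative of $u$ is therefore a weak solution of $\Delta z+g(u)z=0$. Testing the equation for $u_t$ with $\varphi^2/u_t$ gives
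\begin{equation}\label{stab}
\int g(u)\varphi^2\le\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\R^N_+).
\end{equation}

\begin{proof}[Proof of Corollary \ref{three}]
By Theorem \ref{half}, we may assume that $u>0$ and $u_t>0$. From here we follow the argument of \cite{BCN97}, adapted to Lipschitz $f$. We use the following theorem of \cite{BCN93}: \emph{if $f$ is Lipschitz and $u$ is a bounded positive solution of \eqref{P} in $\R^N_+$ with $f(\sup u)\le0$, then $u$ depends only on $t$.} So it is enough to show that $f(\sup u)=0$.

Let $z(x)=\lim_{t\to\infty}u(x,t)$. By elliptic estimates, the convergence holds in $C^2_{\loc}(\R^2)$, $-\Delta z=f(z)$, and $\nabla z$ is bounded. Also $\sup z=\sup u$.

Fix $\chi\in C_c^\infty(1,2)$ with $\int\chi^2=1$. Along a subsequence, the functions
\[
c_k(x)=\int g(u(x,ks))\,\chi(s)^2\,ds
\]
converge weakly-$*$ in $L^\infty(\R^2)$ to some $c$. Let $\xi\in C_c^\infty(\R^2)$. Use $\varphi=k^{-1/2}\xi(x)\chi(t/k)$ in \eqref{stab}, and test the equation for $u_{x_i}$ with $k^{-1}\xi(x)\chi(t/k)^2$. Letting $k\to\infty$, we obtain
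\[
\int c\,\xi^2\le\int|\nabla\xi|^2\quad\text{for all }\xi,\qquad \Delta z_{x_i}+c\,z_{x_i}=0\quad\text{weakly in }\R^2 .
\]
By the Allegretto--Piepenbrink theorem \cite[\S C.8]{S}, the first inequality implies that $\Delta P+cP=0$ has a positive weak solution $P\in C^1(\R^2)$.

The quotient $\phi_i=z_{x_i}/P$ satisfies $\operatorname{div}(P^2\nabla\phi_i)=0$. Testing with $\xi^2\phi_i$ gives
\[
\int\xi^2P^2|\nabla\phi_i|^2\le4\|\nabla z\|_\infty^2\int|\nabla\xi|^2 .
\]
In $\R^2$, logarithmic cutoffs equal to $1$ on any given ball make the right side arbitrarily small. Hence each $\phi_i$ is constant, and $\nabla z=Pe$ for a fixed $e\in\R^2$.

So $z$ is constant or a bounded monotone function of one variable. In either case $\sup z$ is a zero of $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{incr}]
By Theorem \ref{half}, we only need to exclude $u_t>0$. Suppose it holds.

First, $\inf_xu(x,1)>0$. Otherwise, by Lemma \ref{growth} or by (A2), a sequence of horizontal translates converges to a solution $u_\infty$ with $u_\infty(0,1)=0$. By monotonicity, $u_\infty(0,t)=0$ for $0\le t\le1$. But the equation on the boundary gives $\partial_t^2u_\infty(0,0)=-f(0)>0$, a contradiction.

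It follows that $g(u)\ge\alpha$ almost everywhere in $\{t>1\}$, for some $\alpha>0$. Then \eqref{stab} gives $\alpha\int\varphi^2\le\int|\nabla\varphi|^2$ for all $\varphi\in C_c^\infty(\{t>1\})$. This is false, because $\{t>1\}$ contains arbitrarily large balls.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDGQ} B. Barrios, L. Del Pezzo, J. Garc\'ia-Meli\'an, A. Quaas, \emph{Monotonicity of solutions for some nonlocal elliptic problems in half-spaces}, Calc. Var. Partial Differential Equations 56 (2017); arXiv:1606.01061.

\bibitem{BCN93} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Symmetry for elliptic equations in a half space}, in: Boundary Value Problems for Partial Differential Equations and Applications, Masson, Paris, 1993, 27--42.

\bibitem{BCN96} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Inequalities for second-order elliptic equations with applications to unbounded domains I}, Duke Math. J. 81 (1996), 467--494.

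\bibitem{BCN97} H. Berestycki, L. Caffarelli, L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 25 (1997), 69--94.

\bibitem{BF} N. Beuvin, A. Farina, \emph{One-dimensional symmetry results for semilinear equations and inequalities on half-spaces}, arXiv:2509.08431.

\bibitem{CEG} C. Cort\'azar, M. Elgueta, J. Garc\'ia-Meli\'an, \emph{Nonnegative solutions of semilinear elliptic equations in half-spaces}, J. Math. Pures Appl. 106 (2016), 866--876.

\bibitem{D92} E. N. Dancer, \emph{Some notes on the method of moving planes}, Bull. Austral. Math. Soc. 46 (1992), 425--434.

\bibitem{D09} E. N. Dancer, \emph{Some remarks on half space problems}, Discrete Contin. Dyn. Syst. 25 (2009), 83--88.

\bibitem{F20} A. Farina, \emph{Some results about semilinear elliptic problems on half-spaces}, Math. Eng. 2 (2020), 709--721.

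\bibitem{FS16} A. Farina, B. Sciunzi, \emph{Qualitative properties and classification of nonnegative solutions to $-\Delta u=f(u)$ in unbounded domains when $f(0)<0$}, Rev. Mat. Iberoam. 32 (2016), 1311--1330.

\bibitem{FS17} A. Farina, B. Sciunzi, \emph{Monotonicity and symmetry of nonnegative solutions to $-\Delta u=f(u)$ in half-planes and strips}, Adv. Nonlinear Stud. 17 (2017); arXiv:1701.04720.

\bibitem{FSo} A. Farina, N. Soave, \emph{Symmetry and uniqueness of nonnegative solutions of some problems in the halfspace}, J. Math. Anal. Appl. 403 (2013); arXiv:1212.0516.

\bibitem{FV} A. Farina, E. Valdinoci, \emph{Flattening results for elliptic PDEs in unbounded domains with applications to overdetermined problems}, Arch. Ration. Mech. Anal. 195 (2010), 1025--1058.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

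\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007), 555--579.

\bibitem{S} B. Simon, \emph{Schr\"odinger semigroups}, Bull. Amer. Math. Soc. 7 (1982), 447--526.

\end{thebibliography}
\end{document}
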